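\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\FF{\mathbb F}\def\PP{\mathbb P}
\def\TT{\mathbb T}\def\Af{\mathbb A_f}
\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cI{\mathcal I}\def\cR{\mathcal R}
\def\cU{\mathcal U}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fg{\mathfrak g}
\def\sH{\mathsf H}\def\sA{\mathsf A}\def\sP{\mathsf P}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\GSp{\mathrm{GSp}}
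\def\Sh{\mathrm{Sh}}\def\Frob{\mathrm{Frob}}\def\Iw{\mathrm{Iw}}
\def\Tlr{\mathcal T_{\mathrm{lr}}}\def\sing{\mathrm{sing}}
\def\rb{\overline\rho}\def\oG{\overline G}\def\oB{\overline B}\def\oX{\overline X}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Coker}{Coker}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Arithmetic level raising for $\GSp_4$]{Arithmetic level raising on quaternionic Siegel threefolds at arbitrary primes, weights and levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an arithmetic level raising theorem for quaternionic Siegel threefolds at an odd ramified prime $p$, in every weight and at every level away from $p$, for trivial central character. It identifies the singular Galois cohomology of the middle degree cohomology with the cokernel of a level raising matrix acting on a definite inner form of $\GSp_4$. When the residual image is large, there is no condition on the Frobenius at $p$. For an irreducible generic residual representation with small image, only two characteristic polynomials of Frobenius are excluded. In particular, the rigidity hypotheses and the eigenvalue conditions in Wang's theorem are unnecessary.
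\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $f$ be a newform of weight two with irreducible residual representation, and let $p$ be a good prime. Ribet \cite{Rib84} showed that $f$ is congruent to a form which is new at $p$ as soon as $a_p^2\equiv(p+1)^2$. This congruence has a geometric counterpart. Take a Shimura curve ramified at $p$, and the definite quaternion algebra obtained by exchanging the invariants at $p$ and $\infty$. Away from Eisenstein ideals, the component group of the Jacobian at $p$ is the space of definite automorphic forms modulo $T_p^2-(p+1)^2$; see \cite[\S4]{Rib90}. This identity, now called arithmetic level raising, underlies the first reciprocity law of Bertolini and Darmon \cite{BD}. It holds for every $p$ and every level.

The higher rank versions are much more restrictive. They were found by Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} for unitary groups and by Wang \cite[Theorems 1.4 and 9.4]{W} for $\GSp_4$. In both cases geometry gives a surjection, which an $R=\TT$ theorem turns into an isomorphism. Wang assumes the following about the residual representation $\rb$.
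\begin{itemize}
\item The weight is $(3,3)$, the image of $\rb$ contains $\GSp_4(\FF_\ell)$, and the localized cohomology is torsion free and concentrated in degree three.
\item The representation $\rb$ is \emph{rigid}. This includes a Fontaine--Laffaille condition at $\ell$ and a condition at each ramified prime, and the level is chosen accordingly.
\item One has $\ell\nmid p^2-1$, exactly one pair of eigenvalues of $\rb(\Frob_p)$ is of the form $\pm\{p,p^2\}$, and $2\tr\rb(\Frob_p)\neq\pm(p+1)(p-1)^2$.
\end{itemize}
Sweeting \cite{Swe} avoids rigidity, in weight $(3,3)$ and under stronger conditions on $p$. She uses a surjection from a piece of the monodromy filtration, and replaces the isomorphism by an estimate with bounded error. In this article we prove the isomorphism itself, in a generality close to that of the case of curves.

\subsection{Main results}
Fix distinct odd primes $\ell$ and $p$. Let $E/\QQ_\ell$ be a sufficiently large finite extension, with integers $\cO$, uniformizer $\lambda$ and residue field $k$. Let $B$ be an indefinite quaternion algebra over $\QQ$, ramified at $p$ and split at $\ell$. Let $\oB$ be obtained from $B$ by exchanging the invariants at $p$ and $\infty$. Put $G=\mathrm{GU}_2(B)$ and $\oG=\mathrm{GU}_2(\oB)$, and identify $G(\Af^p)=\oG(\Af^p)$.

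Let $K=\prod_vK_v\subset G(\Af)$ be any neat level with $K_p$ paramodular. Let $L$ be a $K_\ell$-stable lattice in any algebraic representation of $G_E$. As in \cite{W} we work with trivial central character: the centre acts trivially on $L$, and $\Af^\times=\QQ^\times(K\cap\Af^\times)$.

Let $\Sigma$ be a finite set of primes containing $\ell$ and $p$, outside which $K$ is hyperspecial. Let $\TT$ be the spherical Hecke algebra over $\cO$ away from $\Sigma$. The Hecke polynomial at a hyperspecial prime $v$ is
\[
\cQ_v(X)=X^4-T_{v,2}X^3+(vT_{v,1}+v^3+v)X^2-v^3T_{v,2}X+v^6 .
\]
Throughout, $\rb:G_\QQ\to\GSp_4(k)$ is absolutely irreducible with multiplier $\epsilon^{-3}$. The maximal ideal $\fm\subset\TT$ is attached to $\rb$, so that $\cQ_v\equiv\det(X-\rb(\Frob_v))$ modulo $\fm$ for $v\notin\Sigma$.

\begin{definition}\label{def}
Let $\Gamma=\rb(G_{\QQ(\mu_{\ell^\infty})})$.
\begin{enumerate}
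\item We call $\rb$ \emph{generic} if, for some prime $w\notin\Sigma$, the eigenvalues $\alpha_1,\dots,\alpha_4$ of $\rb(\Frob_w)$ satisfy $\alpha_i/\alpha_j\neq w$ for $i\neq j$.
\item We call $p$ \emph{exceptional} if the semisimplification of $\rb|_{G_{\QQ_p}}$ is unramified and Frobenius has characteristic polynomial $(X-up)^2(X-up^2)^2$ for some $u\in\{\pm1\}$.
\item Following \cite[Definition 7.5.6]{BCGP}, we call $\rb$ \emph{vast} if three conditions hold. The group $\Gamma$ is absolutely irreducible. Every nonzero $\overline k[\Gamma]$-submodule of $\mathfrak{sp}_4$ contains a nonzero vector fixed by an element of $\Gamma$ with four distinct eigenvalues. Either $H^1(\Gamma,\mathfrak{sp}_4)=0$ or $\mu_\ell\not\subset\QQ(\ad\rb)$.
\end{enumerate}
\end{definition}
By Chebotarev's theorem, $\rb$ is generic if it is vast, and also if $\mu_\ell\not\subset\QQ(\ad\rb)$.

Let $\Sh$ be the Shimura threefold of $G$ of level $K$, and let $\sH$ be the torsion free quotient of $H^3_c(\Sh_{\overline\QQ},L)_\fm$. Let $S$ be the localization at $\fm$ of the module of $L$-valued automorphic forms on $\oG$ of level $K^p\GSp_4(\ZZ_p)$. The level raising matrix is the endomorphism
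\[
\Tlr=\begin{pmatrix}T_{p,1}+(p+1)(p^2+1)&-(p+1)T_{p,2}\\-(p+1)T_{p,2}&T_{p,1}+(p+1)(p^2+1)\end{pmatrix}
\]
of $S^2$. It is the negative of the matrix computed in \cite[\S6]{W}.

\begin{theorem}[Arithmetic level raising]\label{main}
Suppose that $\rb$ is generic. If $p$ is exceptional, suppose also that $\rb$ is vast. Then $H^1_\sing(\QQ_{p^2},\sH(2))$ is the torsion submodule of $H^1(I_p,\sH(2))$, and there are canonical $\TT$-linear isomorphisms
\[
H^1_\sing(\QQ_{p^2},\sH(2))\cong\Coker(\Tlr)\cong S/\cQ_p(p)S\oplus S/\cQ_p(-p)S .
\]
\end{theorem}

\begin{corollary}\label{big}
If $\ell\geq5$ and the image of $\rb$ contains $\Sp_4(\FF_\ell)$, then the conclusion of Theorem \ref{main} holds with no condition on $\rb|_{G_{\QQ_p}}$ or on the class of $p$ modulo $\ell$.
\end{corollary}

Wang's condition $\ell\nmid p(p^2-1)$ forces $\ell\geq5$. Under his hypotheses one of $\cQ_p(\pm p)$ is invertible on $S$, so the right hand side is $S/\det(\Tlr)S$ and we recover \cite[Theorem 9.4(1)]{W}. When both $p$ and $-p$ are eigenvalues of Frobenius, the cokernel replaces the determinant.

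\begin{remark}
For $\ell\geq5$ and generic $\rb$, passing to the torsion free quotient changes nothing. Indeed $H^i(\Sh_{\overline\QQ},L/\lambda)_\fm=0$ for $i<3$, by \cite[Theorem 1.5]{YZ} at a level which trivializes $L/\lambda$, and the boundary does not contribute at $\fm$. Our proofs use no such vanishing theorem.
\end{remark}

We also extend the degree four part of Wang's theorem on Tate cycles \cite[Theorem 1.5]{W}. Let $\oX$ be the geometric special fibre at $p$. The components of its supersingular locus form two families, and restriction to them gives a map $\deg:H^4_c(\oX,L(2))_\fm\to S^2$.

\begin{theorem}\label{tate}
Under the hypotheses of Theorem \ref{main}, the map $\deg$ and specialization induce an isomorphism
\[
H^4_c(\oX,L(2))_\fm\cong S^2\oplus H^4_c(\Sh_{\overline\QQ},L(2))_\fm .
\]
\end{theorem}

\subsection{Methods and prospects}
The proof has three ingredients.

The first is a relation between $1$-cycles, obtained by cutting the supersingular surfaces with their tangent planes (\S\ref{s:PL}). It shows that an explicit Hecke operator $t$ kills the defect in the exact sequence of vanishing cycles. This operator is invertible unless $p$ is exceptional, and it takes the place of the $R=\TT$ theorem.

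The second is an Ihara lemma for $\oG$ (\S\ref{s:Ihara}). We restrict a hypothetical counterexample to $\SL_1(\oB)\times\SL_1(\oB)$, in the spirit of Burger and Sarnak \cite{BS}, and contradict a Taylor--Wiles dimension count for $\GL_2$. The passage to Taylor--Wiles level is a norm relation like those of Euler systems. We prove it with the Brauer homomorphism of Treumann and Venkatesh \cite{TV}.

The third is needed only at exceptional primes (\S\ref{s:exc}). We patch, and determine the patched module on a small resolution of the local deformation ring. The study of patched modules as reflexive sheaves is due to Manning \cite{Man}; see also \cite{FS}. Manning and Shotton \cite{MS} used patching in a different way to prove Ihara's lemma for Shimura curves. We need neither multiplicity one nor self-duality of the patched module, and this is why the level can be arbitrary.

One expects Theorem \ref{main} for every irreducible $\rb$. We do not know how to remove vastness at the exceptional primes, or genericity when it fails. We do not treat $\ell=2$ or $p=2$.

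\subsection{Notations and conventions}
Frobenius elements are geometric, $\epsilon$ is the cyclotomic character, $I_p$ is the inertia group at $p$, and $H^1_\sing(\QQ_{p^2},M)=H^1(I_p,M)^{\Frob_p^2}$. The letter $u$ always denotes a sign. For lattices, $x\subset^iy$ means that $y/x$ has length $i$. We write $\Delta_v$ for the maximal $\ell$-quotient of $\FF_v^\times$. All statements are insensitive to enlarging $E$ and $\Sigma$.

\section{Quaternionic unitary Shimura variety}
\subsection{Lattices and Shimura sets}
Write $\oG(\QQ_p)=\GSp(V_p)$. A lattice in $V_p$ is \emph{hyperspecial} if it is self-dual for a multiple of the symplectic form. A lattice $x$ is \emph{paramodular} if $px^\vee\subset^2x\subset^2x^\vee$ for such a multiple. An \emph{edge} $e$ is a pair $\Lambda_2\subset^2\Lambda_0$ of hyperspecial lattices. We write $x\in e$ if $\Lambda_2\subset^1x\subset^1\Lambda_0$. An edge contains $p+1$ paramodular lattices. For a given $x$ there are $p+1$ choices of $\Lambda_0$ and $p+1$ choices of $\Lambda_2$, and every such pair is an edge.

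Each type of lattice gives a finite set $\oG(\QQ)\backslash(\{\text{lattices}\}\times\oG(\Af^p)/K^p)$, with a local system defined by $L$. Localizing its sections at $\fm$ gives $S=S(L)$ in the hyperspecial case and a module $S_1=S_1(L)$ in the paramodular case. We omit the adelic variable from formulas. Since $K$ is neat, these modules are dual to $S(L^\vee)$ and $S_1(L^\vee)$. Here we use that the centre acts trivially, so that spherical Hecke operators are their own transposes.

\subsection{The supersingular locus}
Let $X/\ZZ_p$ be the PEL model of $\Sh$. The following description is due to Wang \cite{W20} and Oki \cite{Oki}. We use it in the form given in \cite[\S\S2.3--2.5]{W}, with indices taken under the Rapoport--Zink uniformization.

\begin{theorem}\label{geom}
\begin{enumerate}
\item The scheme $X$ is smooth outside finitely many points of $\oX$, indexed by the paramodular lattices. At these points it has local equation $z_1z_2-z_3z_4=p$, and the kernel of Frobenius on the abelian variety is the kernel of a uniformizer of $B_p$.
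\item Each hyperspecial $\Lambda$ gives two supersingular surfaces $D_0(\Lambda)$ and $D_2(\Lambda)$. Each has equation $\langle z,z^{(p)}\rangle=0$ in the projective space of a four dimensional symplectic space over $\FF_p$. Its $\FF_p$-points are the singular points $x\subset^1\Lambda$, respectively $x\supset^1\Lambda$. Its rational isotropic lines are the curves $D_e=D_0(\Lambda_0)\cap D_2(\Lambda_2)$ for the edges $e$ having $\Lambda$ as the corresponding end. The rational points of $D_e$ are the $x\in e$.
\item The blow-up $\widetilde X$ of $\oX$ at the singular points is smooth, with exceptional divisors $C_x\cong\PP^1\times\PP^1$. The two factors correspond to the two eigenspaces of $\ZZ_{p^2}\subset B_p$ on the Lie algebra. The strict transform $\widetilde D_i(\Lambda)$ is the blow-up of $D_i(\Lambda)$ at its rational points. It meets $C_x$ transversally in a line, whose class $r_i(x)$ depends only on $i$. The classes $r_0(x)$ and $r_2(x)$ are those of the two rulings.
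\end{enumerate}
\end{theorem}

\subsection{Galois representations}
Since $\rb$ is irreducible, only cuspidal representations of general type contribute at $\fm$.

\begin{theorem}\label{galois}
One has $\sH\otimes E=H^3(\Sh_{\overline\QQ},L)_\fm\otimes E$, and $\TT$ acts semisimply on $\sH\otimes E$, $S\otimes E$ and $S_1\otimes E$. Let $\chi$ be an eigensystem in one of these spaces.
\begin{enumerate}
\item It comes from a cuspidal representation $\Pi$ of $\GSp_4$ of general type. At a prime where the inner form splits, any automorphic representation giving $\chi$ has its component in the $L$-packet of $\Pi$.
\item There is a lift $\rho_\chi:G_\QQ\to\GSp_4(\overline E)$ of $\rb$ with multiplier $\epsilon^{-3}$. At every $v\neq\ell$ it is pure of weight $3$ and corresponds to $\Pi_v$. At $\ell$ it is de Rham, with regular Hodge--Tate weights determined by $L$ and inertial type determined by $\Pi_\ell$.
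\item If $\chi$ occurs in $\sH$, then $\Pi_p$ has type $\mathrm{IIa}$. Moreover, every $g\in G_\QQ$ acting on the $\chi$-eigenspace is killed by the characteristic polynomial of $\rho_\chi(g)$.
\end{enumerate}
\end{theorem}
The transfer statements are \cite[Theorems 11.4 and 11.5]{RW}; see also \cite[\S4]{W}. Part (2) is in \cite{Sor,Mok}. The last assertion is the congruence relation \cite{Wed} combined with Chebotarev's theorem.

We recall that a tempered representation with a paramodular fixed vector is unramified or of type IIa \cite[Table A.15]{RS}. For type IIa, inertia acts on $\rho_\chi$ through a monodromy operator $N$ of rank one. The eigenvalues of $\Frob_p$ are then
\begin{equation}\label{IIa}
up,\quad up^2,\quad\alpha,\quad p^3/\alpha,\qquad\text{with }|\alpha|=p^{3/2},
\end{equation}
and the image of $N$ is the eigenline for $up$.

\section{The level raising matrix}
\begin{construction}
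For $f\in S$ and $g\in S_1$ put
\[
\theta_0f(x)=\sum_{x\subset^1\Lambda}f(\Lambda),\qquad
\theta_2f(x)=\sum_{\Lambda\subset^1x}f(\Lambda),\qquad
tg(x)=\sum_{e\ni x}\sum_{y\in e}g(y).
\]
Define $\theta:S^2\to S_1$ by $\theta(f_0,f_2)=\theta_0f_0-\theta_2f_2$. A star denotes the transpose of the corresponding map for $L^\vee$. Put
\[
\sA=\Coker\theta,\qquad\sP=\ker\theta^*,
\]
and let $\nu:\sP\to\sA$ be the natural map.
\end{construction}
The Atkin--Lehner involution $x\mapsto px^\vee$ commutes with $t$ and exchanges $\theta_0$ and $\theta_2$. Let $S_1^u$ be its eigenspace for $-u$. As $\ell$ is odd, $\theta$ is the direct sum of the maps $\theta^u=\theta_0-u\theta_2:S\to S_1^u$. Up to units, $\theta^*$ is the direct sum of the maps $\theta_0^*:S_1^u\to S$. Accordingly $\sA=\bigoplus_u\sA^u$ and $\sP=\bigoplus_u\sP^u$.

\begin{lemma}\label{hecke}
We have $\theta^*\theta=\Tlr$, and
\[
\theta_0^*\theta^u=p^{-3}\cQ_p(up),\qquad t\theta^u=\theta^u\bigl(2p(p+1)-uT_{p,2}\bigr).
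\]
\end{lemma}
\begin{proof}
A hyperspecial lattice contains $(p+1)(p^2+1)$ paramodular lattices of colength one. Two distinct hyperspecial lattices contain a common one exactly when their relative position is $T_{p,1}$, and it is then their intersection. Thus $\theta_0^*\theta_0=T_{p,1}+(p+1)(p^2+1)$. Counting the points of an edge gives $\theta_0^*\theta_2=(p+1)T_{p,2}$. The first two formulas follow.

To compute $t\theta_0f(x)$, fix $\Lambda_2\subset^1x$. In the symplectic space $p^{-1}\Lambda_2/\Lambda_2$, the lattice $x$ is a line, and the edges ending in $\Lambda_2$ are the Lagrangian planes. For a Lagrangian $P'$ we count the pairs $(P,y)$, where $P\supset x$ is Lagrangian and $y\subset P\cap P'$ is a line. There is one pair if $x\not\subset P'$, and there are $2p+1$ otherwise. Summing over $\Lambda_2$ gives $t\theta_0=\theta_2T_{p,2}+2p(p+1)\theta_0$. The last formula follows by symmetry.
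\end{proof}

\begin{lemma}\label{eigen}
Let $\chi$ occur in $\sA^u\otimes\overline E$ or $\sP^u\otimes\overline E$. Then $\rho_\chi$ has the form \eqref{IIa} at $p$, with the same sign $u$, and $t$ acts on the eigenspace by
\[
2p(p+1)-u\tr\rho_\chi(\Frob_p)=p(p+1)-u(\alpha+p^3/\alpha).
\]
In particular $t$ is invertible on $\sP\otimes E$, and it is invertible on $\sP$ if $p$ is not exceptional. The map $\nu\otimes E$ is an isomorphism.
\end{lemma}
\begin{proof}
An irreducible representation with a paramodular vector is a subquotient of an unramified principal series. The paramodular vectors of these principal series form a vector bundle of rank two over the torus of parameters. It is the sum of two Atkin--Lehner eigenlines, generically spanned by the images of the spherical vector under $\theta^{\pm}$. By continuity, Lemma \ref{hecke} gives the scalars by which $t$ and $\theta^u\theta_0^*$ act on these lines for every parameter. On the $\chi$-eigenspace of $S_1^u$ they are therefore $2p(p+1)-u\tr\rho_\chi(\Frob_p)$ and $p^{-3}\det(up-\rho_\chi(\Frob_p))$.

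The second operator vanishes on $\sA^u$ and on $\sP^u$. So $up$ is an eigenvalue of Frobenius, and purity gives \eqref{IIa}. The scalar by which $t$ acts is nonzero because $|\alpha|=p^{3/2}$. It is a non-unit only when $\{\alpha,p^3/\alpha\}\equiv\{up,up^2\}$. Finally, purity shows that $\cQ_p(up)$ is invertible on $S\otimes E$, which gives the last assertion.
\end{proof}

\section{Galois deformation rings}\label{s:TW}
We recall the standard Taylor--Wiles constructions for $\GSp_{2n}$ with $n=1,2$. See \cite{DDT,Kis} for $n=1$ and \cite[\S\S2.4, 7.4--7.9]{BCGP} for $n=2$.

Let $\overline r:G_{\QQ,\Sigma}\to\GSp_{2n}(k)$ be odd, and absolutely irreducible over $\QQ(\mu_\ell)$. Put $\fg=\mathfrak{sp}_{2n}$ and $j=|\Sigma|\dim\GSp_{2n}-1$, and fix $q\geq\dim H^1(G_{\QQ,\Sigma},\fg(1))$. A \emph{Taylor--Wiles set of level $m$} is a set $Q$ of $q$ primes $v\equiv1\bmod\ell^m$ outside $\Sigma$, such that each $\overline r(\Frob_v)$ has distinct eigenvalues and
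\[
H^1(G_{\QQ,\Sigma},\fg(1))\longrightarrow\bigoplus_{v\in Q}H^1(\QQ_v,\fg(1))
\]
is injective. For $n=2$ and $\overline r$ vast, such sets exist for every $m$ \cite[\S7.6]{BCGP}.

Let $M$ be the localization at $\overline r$ of a module of automorphic forms of neat level, on $\oB^\times$ in weight two or on $\oG$. At each $v\in Q$, take the kernel of the map from the Iwahori subgroup to the $\ell$-part $\Delta_v^n$ of the adjoint torus over $\FF_v$. Localize further at an ordering of the eigenvalues of each $\overline r(\Frob_v)$, and call the result $M_Q$. Put $\Delta_Q=\prod_{v\in Q}\Delta_v^n$.

\begin{theorem}\label{TW}
\begin{enumerate}
\item The module $M_Q$ is free over $\cO[\Delta_Q]$. Trace and pullback induce isomorphisms $(M_Q)_{\Delta_Q}\cong M\cong M_Q^{\Delta_Q}$, also modulo $\lambda$. They commute with the Hecke operators away from $Q$.
\item Put $\cO_\infty=\cO[[y_1,\dots,y_{nq+j}]]$. It acts on $M_Q^\square=M_Q[[y_{nq+1},\dots,y_{nq+j}]]$, the first $nq$ elements $1+y_i$ acting as generators of $\Delta_Q$. This action factors through that of the $\Sigma$-framed deformation ring $R_Q$ with fixed multiplier.
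\item With the local conditions described below, $R_Q$ is a quotient of $R_p^\square\widehat\otimes R^p$. Here $R_p^\square$ is the lifting ring at $p$, and $R^p$ is independent of $Q$ and $\cO$-flat of relative dimension $nq+j-\dim\fg$.
\end{enumerate}
\end{theorem}
At $v\in\Sigma\setminus\{\ell,p\}$ we take the maximal flat quotient of the lifting ring. At $\ell$ we take potentially semistable lifts of the given weights, with inertial type in the finite set allowed by the level. These rings have relative dimensions $\dim\fg$ and $\dim\fg+n^2$, by \cite[Theorem 3.3.4]{Kis08} and the main local theorem of \cite{BG}. The ring $R^p$ is obtained from their tensor product by adjoining $nq+|\Sigma|-1-n^2$ variables.

For $n=1$ we do not fix the central character on $M$. It runs through the characters of a finite group independent of $Q$. We fix the determinant by twisting with the square root of the $\ell$-part of the central character.

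\section{Ihara's lemma}\label{s:Ihara}
\begin{theorem}\label{ihara}
If $\rb$ is generic, then $\theta$ is injective modulo $\lambda$. Hence $\sA$ is torsion free and dual to $\sP(L^\vee)$, the map $\theta^*$ is surjective, and
\[
\sA/\nu\sP\cong\Coker(\Tlr)\cong\bigoplus_uS/\cQ_p(up)S .
\]
\end{theorem}

We use the diagonal subgroup $\SL_1(\oB)\times\SL_1(\oB)\subset\oG$. At a split prime $v$ we write it as $\SL_2^{(1)}\times\SL_2^{(2)}\subset\Sp_4$. Let $\Iw\subset\SL_2(\ZZ_v)$ be the Iwahori subgroup and $\Iw'$ the kernel of $\Iw\to\Delta_v$. Let $\tau_v$ and $U_v$ be the Hecke operators of $\mathrm{diag}(v,v^{-1})$ at levels $\SL_2(\ZZ_v)$ and $\Iw$. On an eigenform for $\GL_2$ with Galois representation $r$, the operator $\tau_v$ acts by $v\tr\ad^0r(\Frob_v)-1$.

\subsection{A dimension count for $\GL_2$}
\begin{lemma}\label{count}
In \S\ref{s:TW} take $n=1$, with hyperspecial level at $p$. Let $P\in k[X]$ be nonzero. If $Q$ is a Taylor--Wiles set of sufficiently large level, then $\sum_{d\in\Delta_Q}d$ kills every $F\in M_Q/\lambda$ with $P(\tau_p)F=0$.
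\end{lemma}
\begin{proof}
The ring $R_p^\square$ acts through its unramified quotient $R_p^{\mathrm{ur}}$, a power series ring in three variables over $\cO$. The element $P(\tau_p)$ of $R_p^{\mathrm{ur}}/\lambda$ is nonzero. So the ring $R_0=(R_p^{\mathrm{ur}}\widehat\otimes R^p)/(\lambda,P(\tau_p))$, which is independent of $Q$, has dimension at most $q+j-1$.

Let $Q$ have level $m$. Put $h=\ell^m$, $\mathfrak y=(y_1,\dots,y_{q+j})$ and $a=\dim_kM/\lambda$. The module $\overline M=M_Q^\square/(\lambda,\mathfrak y^h)$ is free of rank $a$ over $k[[y_1,\dots,y_{q+j}]]/\mathfrak y^h$. An element $F$ with nonzero norm is part of a basis. If $P(\tau_p)F=0$, then the kernel of $P(\tau_p)$ on $\overline M$ has length at least $h^{q+j}/(q+j)!$, and so does the cokernel.

On the other hand, $\overline M/\mathfrak y$ has length $a$. So $\overline M$ is generated by $a$ elements over $R_Q$, and is killed by the $ah$-th power of the maximal ideal. The cokernel is therefore a quotient of $(R_0/\fm_{R_0}^{ah})^a$, whose length is $O(h^{q+j-1})$. This is impossible for large $m$.
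\end{proof}

\subsection{Two local lemmas}
Let $w\neq\ell$ be an odd prime and $J\subset\SL_2^{(1)}(\ZZ_w)$ the pro-$w$ Iwahori subgroup. Put $\psi_J(g)=\psi(g_{12}+g_{21}/w)$, where $\psi$ is an additive character which is trivial on $w\ZZ_w$ but not on $\ZZ_w$.

\begin{lemma}\label{type}
Let $\Pi$ be a smooth representation of $\mathrm{PGSp}_4(\QQ_w)$ over $\overline k$. Suppose that it is generated by a nonzero spherical eigenvector whose parameter satisfies Definition \ref{def}(1). Then $\Pi$ has a nonzero vector on which $J$ acts by $\psi_J$, and which is fixed by a conjugate of $\Iw'$ in $\SL_2^{(2)}$.
\end{lemma}
\begin{proof}
The group $J\times\Iw'$ has pro-order prime to $\ell$, so we may pass to an irreducible quotient. This has an Iwahori fixed vector, so it embeds in the principal series of an unramified character $\mu$ with the given parameter \cite[II.3]{Vig}. The Jacquet integral is a Whittaker functional on the principal series. Its value on the spherical vector is $\prod_{\beta>0}(1-w^{-1}\mu(\beta^\vee(w)))$ by \cite{CS}. This is an identity of Laurent polynomials in $\mu$ over $\ZZ[w^{-1/2},\mu_{w^\infty}]$, so it holds over $\overline k$. The value is nonzero by hypothesis. Thus $\Pi$ has a Whittaker model, which we take with respect to $\psi$.

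Let $Z$ be the upper unipotent subgroup of $\SL_2^{(2)}$. Consider the Klingen parabolic whose unipotent radical has centre $Z$. Its quotient by $Z$ and the scalars is the mirabolic subgroup $P_3\subset\GL_3$ \cite[\S2.5]{RS}. The Whittaker functions of $\Pi$ restrict to $P_3$, and the restrictions include all compactly supported Whittaker functions on $P_3$ \cite[III.1]{Vig}. The product of $\SL_2^{(1)}$ and the diagonal torus of $\SL_2^{(2)}$ maps to $\GL_2\subset P_3$ by $(g,a)\mapsto ag$.

Let $T'$ be the diagonal subgroup of $\Iw'$. We can therefore find $W$ in the Whittaker model with $W(1)=1$, whose restriction to $P_3$ transforms under $J\times T'$ by $\psi_J\otimes1$. After averaging, $W$ itself transforms in this way. For some $c$, it is fixed by the lower unipotent matrices in $\SL_2^{(2)}$ with entry in $w^c\ZZ_w$. Now average $W$ over the elements of $Z$ with entry in $w^{1-c}\ZZ_w$. This does not change $W(1)$. By the Iwahori factorization, the result is fixed by a conjugate of $\Iw'$.
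\end{proof}

\begin{lemma}\label{norm}
Let $v\equiv1\bmod\ell$. Let $f$ be a spherical vector in a smooth representation of $\Sp_4(\QQ_v)$ over $k$, on which every Hecke operator acts by its degree. Write $U=U_v^{(1)}$ and $\tau=\tau_v^{(2)}$. Then the subrepresentation generated by $f$ contains a vector $\widetilde f$ fixed by $\Iw'\times\SL_2(\ZZ_v)$ such that
\[
\sum_{d\in\Delta_v}d\widetilde f=(U-1)^4(U^2-\tau U+1)^4f .
\]
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of self-dual lattices, and $C_c(\Omega)$ the space of $k$-valued functions with finite support. Its endomorphism ring is the spherical Hecke algebra $\cH$. There is an equivariant map from $C_c(\Omega)$ to our representation, sending the delta function $\varphi_0$ of the standard lattice to $f$. Under this map $\cH$ acts by the degree. Put $C=\Iw\times\SL_2(\ZZ_v)$, and view $\Delta_v\times\Delta_v$ as the $\ell$-part of its diagonal torus. This is a Sylow $\ell$-subgroup of $C$.

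\emph{Step 1: a criterion for being a norm.} Suppose that the stabilizer in $C$ of a lattice has trivial image in the quotient $\Iw/\Iw'$. Then the indicator function of its orbit is the norm of a function invariant under $\Iw'\times\SL_2(\ZZ_v)$. Otherwise, the orbit meets the fixed set $\Omega^s$ of some $s=(s_1,s_2)\in\Delta_v^2$ with $s_1\neq1$. This fixed set consists of the lattices which split along the eigenspaces of $s$. It is therefore contained in the fixed set of $(s_1,1)$, $(s_1,s_1)$ or $(s_1,s_1^{-1})$. The last two elements are conjugate in $C$. So a $C$-invariant function is a norm if it vanishes on $\Omega^s$ for $s=(s_1,1)$ and for $s=(s_1,s_1)$.

\emph{Step 2: restriction to fixed sets.} The centralizer $M$ of $s$ is the Klingen or the Siegel Levi subgroup, and $\Omega^s=M(\QQ_v)/M(\ZZ_v)$. Let $\varphi$ be $C$-invariant. In a Hecke sum evaluated at a point of $\Omega^s$, the nontrivial $s$-orbits of terms cancel, as their sizes are divisible by $\ell$. Let $a_i$ denote translation by $\mathrm{diag}(v,v^{-1})\in\SL_2^{(i)}$. It follows that on $\varphi|_{\Omega^s}$:
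\begin{itemize}
\item $U$ acts as $a_1$;
\item $\tau$ acts as $a_2+a_2^{-1}$ in the Siegel case;
\item $\cH$ acts through the ring homomorphism $\cH\to\cH_M$ which restricts kernels to $\Omega^s\times\Omega^s$.
\end{itemize}
Restricting further to the standard apartment gives a ring homomorphism $\cH_M\to k[a_1^{\pm1},a_2^{\pm1}]$. By the Cartan decomposition, it identifies $\cH_M$ and $\cH$ with the invariants of their Weyl groups. The degree becomes evaluation at $a_1=a_2=1$.

\emph{Step 3: the annihilating polynomial.} Put $z=a_1$ in the Klingen case and $z=a_1a_2$ in the Siegel case. This element is central in $M$, so it lies in $\cH_M$. It is a root of $P_z(X)=\prod_{z'}(X-z')\in\cH[X]$, where $z'$ runs through the four Weyl conjugates of $z$. The product $P_{a_1a_2}(Ua_2)P_{a_1a_2}(Ua_2^{-1})$ can be written as a polynomial $P'(U,\tau)$ over $\cH$, with $\tau=a_2+a_2^{-1}$. By Step 2, the function $P_{a_1}(U)P'(U,\tau)\varphi_0$ vanishes on both fixed sets. By Step 1 it is a norm. Its image is $(U-1)^4(U^2-\tau U+1)^4f$.
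\end{proof}

\subsection{Proof of Theorem \ref{ihara}}
The consequences follow from the first assertion for $L$ and $L^\vee$, together with Lemma \ref{hecke}. Suppose that some $\theta^u$ is not injective modulo $\lambda$. Shrink $K_\ell$ and take a coordinate in $L/\lambda$. We obtain a nonzero $k$-valued automorphic form $f$ on $\oG$, with trivial central character, killed by $\theta^u$ and by $\fm$.

\emph{Step 1: a relation at $p$.} Write $V_p=V_1\oplus V_2$ according to the two factors $\SL_2^{(i)}$, and choose the base lattice compatibly. Let $x=x_1\oplus x_2$ be paramodular, with $x_2$ of smaller volume. The hyperspecial neighbours of $x$ are obtained by enlarging $x_2$ or by shrinking $x_1$. Let $b_i$ be the adjacency operator on the tree of $\SL_2^{(i)}$. On such lattices the equation $\theta^uf=0$ reads $b_2f=ub_1f$. Hence $b_1^2f=b_2^2f$, that is,
\begin{equation}\label{rel}
\tau_p^{(1)}f=\tau_p^{(2)}f .
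\end{equation}
The same relation holds for every vector in the $\oG(\Af^p)$-module generated by $f$.

\emph{Step 2: restriction.} By Chebotarev's theorem there is a prime $w\geq7$ as in Definition \ref{def}(1). Replace $f$ by the vector given by Lemma \ref{type}. The group $\oG(\QQ)$ is dense in $\oG(\QQ_p)\times\oG(\QQ_w)$. So, after a translation by $\oG(\Af^{pw})$, we may assume that $f(1)\neq0$. Enlarge $\Sigma$ so that it contains $w$ and all our data are in standard position outside $\Sigma$.

The restriction of $f$ to $\SL_1(\oB)\times\SL_1(\oB)$ is nonzero. For any level $K'$, the Shimura set of $\SL_1(\oB)$ embeds in that of $\oB^\times$, because $\QQ_{>0}\cap\widehat\ZZ^\times=1$. Extension by zero commutes with the operators defined by elements of norm one. We thus obtain
\[
0\neq F\in M^{(1)}\otimes M^{(2)},
\]
where the $M^{(i)}$ are spaces of $k$-valued forms on $\oB^\times$ of neat level, hyperspecial at $p$ and outside $\Sigma$. Choose maximal ideals $\fn_1,\fn_2$ at which $F$ has nonzero component. Let $\overline r_1,\overline r_2$ be the attached semisimple Galois representations.

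\emph{Step 3: the residual images.} The groups $J$ and $\Iw'$ have pro-order prime to $\ell$, so the behaviour of $F$ at $w$ lifts to characteristic zero. Thus $\fn_2$ comes from a constituent of a principal series at $w$, for two characters whose ratio has $\ell$-power order on $\ZZ_w^\times$. Hence $\ad\overline r_2(I_w)$ is an $\ell$-group. The ideal $\fn_1$ comes from a representation containing $\psi_J$, which is a twist of a simple supercuspidal. Hence the projective image of $I_w$ under $\overline r_1$ is dihedral of order divisible by $2w$.

Let $\mathcal F_m$ be the field cut out by $\rb$, $\ad\overline r_2$ and $\mu_{\ell^m}$. Its ramification index at $w$ is a power of $\ell$. So the projective image $\Gamma_m$ of $G_{\mathcal F_m}$ under $\overline r_1$ still contains a dihedral group of order $2w$, and is irreducible. Since $w\geq7$, Dickson's classification shows that $\Gamma_m$ either has order prime to $\ell$, or is conjugate to $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ of a field with more than five elements. Hence $H^0(\Gamma_m,\mathfrak{sl}_2)=H^1(\Gamma_m,\mathfrak{sl}_2)=0$; see \cite[Lemma 2.48]{DDT}.

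By inflation and restriction, a nonzero class $\kappa\in H^1(G_{\QQ,\Sigma},\mathfrak{sl}_2(1))$ remains nonzero over $\mathcal F_m(\ad\overline r_1)$. There its values span a nonzero $\Gamma_m$-submodule. As $\Gamma_m$ is irreducible, some regular semisimple $g\in\Gamma_m$ does not have this submodule inside $(g-1)\mathfrak{sl}_2$. As in \cite[Theorem 2.49]{DDT}, a suitable lift $\sigma\in G_{\mathcal F_m}$ of $g$ then satisfies $\kappa(\sigma)\notin(\sigma-1)\mathfrak{sl}_2$. Consequently $\overline r_1$ has a Taylor--Wiles set $Q$ of level $m$ whose primes split completely in $\mathcal F_m$.

\emph{Step 4: the contradiction.} For $v\in Q$ we have $\rb(\Frob_v)=1$ and $v\equiv1\bmod\ell$. So the Satake parameter of $f$ at $v$ is that of the trivial representation, and Lemma \ref{norm} applies. Apply it at every $v\in Q$, restrict, and extend by zero. Then project to $M_Q^{(1)}\otimes M^{(2)}_{\fn_2}$, where $M_Q^{(1)}$ is formed at $\fn_1$. We obtain $\widetilde F$ with
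\[
\sum_{d\in\Delta_Q}d\widetilde F=\prod_{v\in Q}(U_v-1)^4(U_v^2-\tau_v^{(2)}U_v+1)^4F_Q .
\]
Here $F_Q$ is the projection of $F$, and it is nonzero by Theorem \ref{TW}(1). The residual eigenvalue of $\tau_v^{(2)}$ is $2$. That of $U_v$ is a ratio of the two eigenvalues of $\overline r_1(\Frob_v)$, so it differs from $1$. Hence the product is invertible, and $\widetilde F$ has nonzero norm.

Let $P$ be the characteristic polynomial of $\tau_p$ on $M^{(2)}$. It does not depend on $Q$, and \eqref{rel} gives $P(\tau_p^{(1)})\widetilde F=0$. Applying a suitable linear form to the second factor, we contradict Lemma \ref{count} for large $m$.\qed

\section{Picard--Lefschetz formula and Tate cycles}\label{s:PL}
From now on $\rb$ is generic. We recall the following from \cite[\S\S5.1, 5.4, 5.6]{W}, which rests on \cite{Ill,LS}. The cohomology of $\Sh$, with or without supports, is that of the nearby cycles on $\oX$. The vanishing cycles at $x$ are generated by $r_0(x)-r_2(x)$, and there is an exact sequence
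\begin{equation}\label{van}
H^3_c(\Sh_{\overline\QQ},L(2))_\fm\xrightarrow{\ \gamma\ }S_1\xrightarrow{\ \partial\ }H^4_c(\oX,L(2))_\fm\longrightarrow H^4_c(\Sh_{\overline\QQ},L(2))_\fm\longrightarrow0 .
\end{equation}
Let $X^\circ$ be the smooth locus of $\oX$. The group $H^4_c(\oX)=H^4_c(X^\circ)$ injects into $H^4_c(\widetilde X)$, since $H^3(C_x)=0$. There $\partial g$ is the class of $\sum_xg(x)(r_0(x)-r_2(x))$.

The map $\gamma$ extends to cohomology without supports. The transpose of this extension for $L^\vee$ is the map $\iota:S_1\to\sH(1)$ induced by cohomology supported at the singular points. Inertia acts on $\sH$ by $1+t_\ell N$, where $t_\ell$ is the tame character and $N=\pm\iota\gamma$. Thus
\begin{equation}\label{inertia}
H^1(I_p,\sH(2))=\sH(1)/\iota\gamma\sH(2).
\end{equation}

\begin{proposition}\label{cycles}
We have $\deg\circ\,\partial=-\theta^*$ and $t\sP\subset\gamma\sH(2)\subset\sP$.
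\end{proposition}
\begin{proof}
If $x$ lies on $D_0(\Lambda)$, then $r_0(x)\cdot\widetilde D_0(\Lambda)=0$ and $r_2(x)\cdot\widetilde D_0(\Lambda)=1$. The symmetric statement holds for $D_2(\Lambda)$. This proves the first formula and the second inclusion.

Let $x$ be a rational point of $D_i(\Lambda)$. On the plane $x^\perp$, the equation of the surface becomes $z_1z_2^p-z_2z_1^p=0$. So this plane section is the reduced union of the $p+1$ lines $D_e\subset D_i(\Lambda)$ through $x$. Let $h_i(\Lambda)$ be the pullback of the class of a plane section to $\widetilde D_i(\Lambda)$, and let $\widetilde D_e$ be the strict transform of $D_e$. Then
\[
h_i(\Lambda)=\sum_{x\in e,\ D_e\subset D_i(\Lambda)}\Bigl(\widetilde D_e+\sum_{y\in e}r_i(y)\Bigr).
\]
Each line through $x$ lies on exactly one surface of each family. Summing over the surfaces through $x$ and subtracting, we find
\[
\sum_{x\subset^1\Lambda}h_0(\Lambda)-\sum_{\Lambda\subset^1x}h_2(\Lambda)=\sum_{e\ni x}\sum_{y\in e}\bigl(r_0(y)-r_2(y)\bigr).
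\]
The uniformization trivializes $L$ on all these curves. Hence $\partial(tg)=h_0(\theta_0^*g)-h_2(\theta_2^*g)$ for $g\in S_1$. This vanishes for $g\in\sP$, so $tg$ lies in the image of $\gamma$.
\end{proof}

\begin{corollary}\label{dual}
The map $\iota$ induces an injection $\sA\to\sH(1)$. Its saturation $\sA'\subset\sA\otimes E$ satisfies $t\sA'\subset\sA$. If the image of $\gamma$ for $L^\vee$ is $\sP(L^\vee)$, then $\sA'=\sA$.
\end{corollary}
\begin{proof}
Let $\sP'$ be the image of $H^3(\Sh_{\overline\QQ},L^\vee(2))_\fm$ in $S_1(L^\vee)$. By Proposition \ref{cycles} and Theorem \ref{galois}, it lies between $t\sP(L^\vee)$ and $\sP(L^\vee)$. It has finite index in $\sP(L^\vee)$ by Lemma \ref{eigen}. By Theorem \ref{ihara} and Poincar\'e duality, $\sA$ and $\sA'$ are the dual lattices of $\sP(L^\vee)$ and $\sP'$. Since $t$ is its own transpose, the claims follow.
\end{proof}

\begin{lemma}\label{frob}
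The element $\Frob_p^2$ acts trivially on $\iota\sA$. It does not have the eigenvalue $1$ on $(\sH(1)/\iota\sA)\otimes E$.
\end{lemma}
\begin{proof}
By Theorem \ref{geom}(1), the $p^2$-Frobenius isogeny at a singular point is $p$ times an isomorphism. So $\Frob_p^2$ acts on the singular points of the prime-to-$p$ tower through a central element. It therefore acts trivially on the singular points of $\oX$ and on the stalks of $L$ there. It preserves each ruling by Theorem \ref{geom}(3). This proves the first claim.

By excision and Theorem \ref{galois}, $(\sH/\iota\sA(-1))\otimes E$ embeds in $H^3(X^\circ,L\otimes E)$. The variety $X^\circ$ is smooth and $L$ is pure of weight zero. So this space has weights at least $3$ by \cite{Del}.
\end{proof}

\section{The exceptional primes}\label{s:exc}
If $p$ is not exceptional, Lemma \ref{eigen} and Proposition \ref{cycles} give $\gamma\sH(2)=\sP$. The aim of this section is the following result.

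\begin{theorem}\label{onto}
If $\rb$ is vast, then $\gamma\sH(2)=\sP$ for every $p$.
\end{theorem}

We drop Tate twists, fix a generator of tame inertia and a Frobenius lift, and regard $\sA$ as a submodule of $\sH$.

\subsection{The monodromy ideal}
Let $\mathbf T$ be the image of $\TT$ in $\End(\sH)$, which we may assume is nonzero. It is reduced. By Carayol's theorem the $\rho_\chi$ glue to a representation $\rho:G_\QQ\to\GL_4(\mathbf T)$, whose image spans $M_4(\mathbf T)$. The next lemma is a variant of results in \cite{BLR,Nek}.

\begin{lemma}\label{typic}
The action of $\mathbf T[G_\QQ]$ on $\sH$ factors through $\rho:\mathbf T[G_\QQ]\to M_4(\mathbf T)$.
\end{lemma}
\begin{proof}
It suffices to show that each eigenspace $\sH_\chi$ is a multiple of the space $V$ of $\rho_\chi$. Let $\mathbf G$ be the Zariski closure of the image of $\rho_\chi$. It is irreducible, has infinite multiplier, and contains a transvection by Theorem \ref{galois}(3). So it is $\GSp_4$ or the normalizer of $\GL_2\times_{\det}\GL_2$. In both cases the elements with distinct eigenvalues are dense, and a representation whose weights are weights of $V$ is a multiple of $V$.

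Let $\widetilde{\mathbf G}$ be the closure of the image of $G_\QQ$ in $\mathbf G\times\GL(\sH_\chi)$. For every $(g,g')\in\widetilde{\mathbf G}$, the characteristic polynomial of $g$ kills $g'$. Hence the kernel $\mathbf U$ of $\widetilde{\mathbf G}\to\mathbf G$ is unipotent. Choose a Levi section. Through it, $\sH_\chi$ is a multiple of $V$ as a $\mathbf G$-module, so $\mathrm{Lie}\,\mathbf U$ is a submodule of a multiple of $\End(V)$.

The elements of $\mathbf G$ with distinct eigenvalues span $\End(V)$, and each of them commutes with itself. So every simple summand of $\End(V)$ has a nonzero vector fixed by one of them. If $\mathbf U\neq1$, such an element $g$ therefore commutes with some $g_1\neq1$ in $\mathbf U$. Then $gg_1$ is not semisimple on $\sH_\chi$, although it is killed by a separable polynomial. Thus $\mathbf U=1$.
\end{proof}

Put $\phi=\rho(\Frob_p)$ and view $N$ in $M_4(\mathbf T)$. Let $\cI\subset\mathbf T$ be the ideal generated by the entries of $N$. Write $\#$ for the adjugate matrix, and put
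\[
c_u=\tr\bigl((\phi^2-p^2)^\#\bigr)\,\bigl(2p(p+1)-u\tr\phi\bigr)^2 .
\]

\begin{proposition}\label{ideal}
We have $\cI\sA\subset\nu\gamma\sH$ and $c_u\nu\sP^u\subset\cI\sA^u$.
\end{proposition}
\begin{proof}
We have $N\sH=\nu\gamma\sH$. By Lemma \ref{eigen} and Proposition \ref{cycles}, this has finite index in $\sA$. Since $N$ has rank one at every $\chi$, we have $NYN=\tr(NY)N$ for all $Y\in M_4(\mathbf T)$. So $NY$ acts on $\sA$ as the scalar $\tr(NY)$. These scalars generate $\cI$, which proves the first inclusion.

By \eqref{IIa}, $p^2$ is a simple eigenvalue of $\phi^2$ at every $\chi$, with eigenline the image of $N$. So $(\phi^2-p^2)^\#$ maps $\sH$ into $\sA'$, and acts on $\sA'$ by its trace $c'$. For $g\in\sP$, Proposition \ref{cycles} gives $t\nu g\in N\sH\subset\cI\sH$. Applying the adjugate gives $c't\nu g\in\cI\sA'$. By Corollary \ref{dual}, $c't^2\nu g\in\cI\sA$. Finally $c't^2=c_u$ on $\sA^u$, by Lemma \ref{eigen}.
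\end{proof}

\subsection{A small resolution}
Fix $u$ and put $\xi=up$. Let $V=\cO^4$, and let $\cG$ be the smooth $\cO$-scheme of symplectic similitudes $\phi$ of $V$ with multiplier $p^3$. Identify $\mathfrak{sp}_4$ with $\Sym^2V$, and define
\[
Y=\{(\phi,N,l)\in\cG\times\mathfrak{sp}_4\times\PP(V):\ \phi|_l=\xi,\ N\in\Sym^2l\},\qquad Y_0=\{N=0\}\subset Y .
\]
The map $Y_0\to\PP(V)$ is a torsor under the stabilizer of a vector in $\Sp_4$. So $Y_0$ is smooth over $\cO$ of relative dimension $9$, with irreducible fibres. The scheme $Y$ is the total space of $\cO(-2)$ over $Y_0$. In this subsection $\cI$ denotes the ideal generated by the entries of the universal $N$. It cuts out the divisor $Y_0$ in $Y$.

\begin{lemma}\label{res}
\begin{enumerate}
\item The locus in $Y_0$ where $\phi-\xi$ has rank at most $2$ has codimension at least $2$.
\item One has $\Gamma(Y,\cI\cO_Y)=\cI\,\Gamma(Y,\cO_Y)$.
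\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $l$. In characteristic zero, $\phi$ acts on $V/l^\perp$ by $p\xi\neq\xi$. So a second eigenvector for $\xi$ lies in $l^\perp$. Its existence means that $\phi$ has the eigenvalue $\xi$ on $l^\perp/l$, and that an off-diagonal linear form kills the eigenline. These are two independent conditions. In the special fibre the locus is a proper closed subset. Indeed, one can choose $\phi$ without the eigenvalue $\xi$ on $l^\perp/l$, and then adjust it by a transvection along $l$. This proves (1).

(2) The subscheme $Y_0\subset\PP^3_\cG$ has codimension $4$ and is cut out by four linear forms. So $\cO_{Y_0}(i)$ has a Koszul resolution by sums of the sheaves $\cO(i-a)$ with $0\leq a\leq4$. For $i\geq1$ these have no higher cohomology. Therefore $\cO[\cG]\otimes\Sym^iV^*\to\Gamma(Y_0,\cO(i))$ is surjective. Hence every element of $\Gamma(Y,\cI\cO_Y)=\bigoplus_{i\geq1}\Gamma(Y_0,\cO(2i))$ is a polynomial over $\cO[\cG]$ in the entries of $N$, without constant term.
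\end{proof}

Fix $\overline\phi\in\cG(k)$ and $b\geq0$. Put $\cR=\widehat\cO_{\cG,\overline\phi}[[z_1,\dots,z_b]]$ and $d=\dim\cR$. Put $\delta=\det(\phi-\xi)$, and let $\cR[[N]]$ be the completion of $\cR\otimes\cO[\mathfrak{sp}_4]$ at the origin.

\begin{proposition}\label{algebra}
Let $P\subset A$ be finite $\cR[[N]]$-modules, each zero or of depth $d$, and killed by the ideal of the image of $Y$. Suppose that $A/P$ is killed by $\cI$ and is free over $\cR/\delta$. Suppose also that $cP\subset\cI A$ for some $c\in\cO[\cG]$ which is nonzero on $Y_0$. Then $P=\cI A$.
\end{proposition}
\begin{proof}
We may assume $A\neq0$. Let $\widehat Y$ and $\widehat Y_0$ be the base changes of $Y$ and $Y_0$ to $\cR[[N]]$. They are regular and projective over $\cR[[N]]$, and their common closed fibre is a projective space. So both are integral, and $\widehat Y$ has dimension $d$ at its closed points. Let $\Spec R$ be the image of $\widehat Y$.

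Let $\cU\subset\Spec R$ be the open set where $N\neq0$ or $\phi-\xi$ has rank $3$. Over $\cU$ the line $l$ is determined scheme-theoretically by $(\phi,N)$. So $\widehat Y\to\Spec R$ is an isomorphism over $\cU$, and $R$ is a domain of dimension $d$. By Lemma \ref{res}(1), the complement of $\cU$ has codimension at least $3$ in $\widehat Y$, and hence in $\Spec R$. The modules $A$ and $P$ are maximal Cohen--Macaulay over $R$. They are therefore vector bundles on $\cU$, and are equal to their sections over $\cU$.

The inclusion $\cI A\subset P$ of vector bundles on $\cU$ is an equality outside the irreducible divisor $\cU_0=\cU\cap\widehat Y_0$. It is also an equality at the generic point of $\cU_0$, where $c$ is invertible. So it is an equality on $\cU$.

Lift an $\cR/\delta$-basis of $A/P$ to get a map $R^s\to A$. Since $R/\cI$ is a quotient of $\cR/\delta$ and acts on $A/P$, this basis is also an $R/\cI$-basis. On $\cU$ we have $A/P=A/\cI A$. So our map is an isomorphism along $\cU_0$. Its determinant therefore vanishes on a divisor of $\cU$ which is disjoint from $\cU_0$.

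Suppose that this divisor is nonempty. Its closure in $\widehat Y$ contains a closed point, and so meets the Cartier divisor $\widehat Y_0$. The intersection has codimension at most $2$ in $\widehat Y$ and avoids $\cU$. This is impossible. Hence $A|_\cU\cong\cO_\cU^s$, and
\[
A\cong\Gamma(\widehat Y,\cO)^s,\qquad P\cong\Gamma(\widehat Y,\cI\cO)^s .
\]
Lemma \ref{res}(2) and flat base change give $P=\cI A$.
\end{proof}

\subsection{Proof of Theorem \ref{onto}}
The map $\nu$ is injective by Lemma \ref{eigen}. So, by Proposition \ref{ideal}, it suffices to prove $\nu\sP^u\subset\cI\sA^u$ for each $u$. If $\rb$ is ramified at $p$, then $\cI$ is the unit ideal and there is nothing to prove. Assume that $\rb$ is unramified at $p$, and put $\overline\phi=\rb(\Frob_p)$.

Choose Taylor--Wiles sets of increasing level, and patch the diagrams
\[
S_Q\xrightarrow{\ \theta^u\ }(S_1^u)_Q\xrightarrow{\ \theta_0^*\ }S_Q
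\]
using Theorem \ref{TW}. We get a diagram $S_\infty\to S_{1,\infty}\to S_\infty$ of $R_p^\square\widehat\otimes R^p$-modules which are finite free over $\cO_\infty$. The action of $\cO_\infty$ factors through $R_p^\square\widehat\otimes R^p$. Modulo $(y_i)$ we recover the original diagram. Modulo any open ideal of $\cO_\infty$, the patched diagram agrees with one at a finite level $Q$.

By Theorem \ref{ihara}, the first map is split injective over $\cO_\infty$ and the second is surjective. Let $A$ be the cokernel of the first and $P$ the kernel of the second. They are free over $\cO_\infty$, and they reduce to $\sA^u$ and $\sP^u$.

Choose a Noether normalization $\cO[[z_1,\dots,z_b]]\to R^p$, so that $b=2q+j-10$. Every eigensystem at finite level is unramified or of type IIa at $p$. So $R_p^\square$ acts through a quotient of $\widehat\cO_{\cG,\overline\phi}[[N]]$. Thus all our modules are finite over $\cR[[N]]$, and the nonzero ones have depth $\dim\cO_\infty=d$.

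The module $S_\infty$ is killed by $\cI$, so it is free over the regular ring $\cR$. By Lemma \ref{hecke}, the composite map $S_\infty\to S_\infty$ is $p^{-3}\delta$. So $P\to A$ is injective, with cokernel $S_\infty/\delta S_\infty$.

At each finite level, Lemma \ref{eigen} shows that the ideal of the image of $Y$ kills $\sA^u_Q$ and $\sP^u_Q$. Proposition \ref{ideal}, applied at that level and projected to the Taylor--Wiles summand, gives $c_u\nu\sP_Q^u\subset\cI\sA_Q^u$. Both statements are invariant under conjugation, so they are preserved by framing. They pass to the limit.

The function $c_u$ is nonzero on $Y_0$, as one sees at a point with eigenvalues \eqref{IIa}. Proposition \ref{algebra} now gives $P=\cI A$. Reducing modulo $(y_i)$ gives $\nu\sP^u=\cI\sA^u$.\qed

\section{Arithmetic level raising and applications}
\begin{proof}[Proof of Theorems \ref{main} and \ref{tate}]
We have $\gamma\sH(2)=\sP$, both for $L$ and for $L^\vee$. This follows from Lemma \ref{eigen} and Proposition \ref{cycles} if $p$ is not exceptional, and from Theorem \ref{onto} otherwise. By Corollary \ref{dual}, $\iota\sA$ is saturated in $\sH(1)$. So \eqref{inertia} gives an exact sequence
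\begin{equation}\label{final}
0\longrightarrow\sA/\nu\sP\longrightarrow H^1(I_p,\sH(2))\longrightarrow\sH(1)/\iota\sA\longrightarrow0 ,
\end{equation}
whose first term is finite and whose last term is torsion free. By Lemma \ref{frob}, the first term is exactly the module of $\Frob_p^2$-invariants of the middle term. Theorem \ref{ihara} identifies it with $\Coker(\Tlr)$. This proves Theorem \ref{main}.

In \eqref{van}, the kernel of specialization is $S_1/\sP$. By Proposition \ref{cycles} and Theorem \ref{ihara}, the map $\deg$ sends it isomorphically onto $S^2$. This proves Theorem \ref{tate}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{big}]
We check that $\rb$ is vast. The perfect group $\Sp_4(\FF_\ell)$ lies in $\Gamma$. It acts absolutely irreducibly on $k^4$ and on $\mathfrak{sp}_4$, and it contains an element of order $\ell^2+1$, which has distinct eigenvalues. By \cite[Theorem 1.1]{ADW}, the transvections in the image of $\rb$ generate a conjugate of $\Sp_4(\FF)$ for a finite field $\FF$. So the projective image lies between $\mathrm{PSp}_4(\FF)$ and $\mathrm{PGSp}_4(\FF)$. Its abelianization has order at most $2$, and hence $\mu_\ell\not\subset\QQ(\ad\rb)$.
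\end{proof}

For reciprocity laws one needs the theorem modulo an ideal. This is available at the level raising special primes of \cite{W}, without any large image hypothesis.

\begin{corollary}
Suppose that $\rb$ is generic and unramified at $p$. Suppose that $p^2$ is a simple eigenvalue of $\rb(\Frob_p)^2$, coming from the eigenvalue $up$ of $\rb(\Frob_p)$. Then for every ideal $\fn\subset\TT$,
\[
H^1_\sing(\QQ_{p^2},\sH(2)/\fn\sH(2))\cong S/(\fn,\cQ_p(up))S .
\]
\end{corollary}
\begin{proof}
The prime $p$ is not exceptional, and $\cQ_p(-up)$ is invertible on $S$. By Theorem \ref{galois}(3) and \eqref{IIa}, the only eigenvalue of $\Frob_p^2$ on $\sH(1)$ which is congruent to $1$ is $1$ itself. By Lemma \ref{frob}, $\Frob_p^2-1$ is then invertible on $\sH(1)/\iota\sA$. So \eqref{final} splits as a sequence of $\TT[\Frob_p^2]$-modules. Since the cokernel of $N$ commutes with reduction modulo $\fn$, the result follows.
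\end{proof}

Finally, we obtain the level raising theorem \cite[Theorem 1.6]{W} without its local hypotheses.

\begin{corollary}
Suppose that $\rb$ is generic, that $S\neq0$, and that $up$ is an eigenvalue of $\rb(\Frob_p)$. Then $\rb$ arises from an automorphic representation of $\oG$ of weight $L$ and level $K^p$ away from $p$, whose component at $p$ has type $\mathrm{IIa}$ with sign $u$.
\end{corollary}
\begin{proof}
By Theorem \ref{ihara}, $\sA^u$ is torsion free and has the nonzero quotient $S/\cQ_p(up)S$. Now apply Lemma \ref{eigen}.
\end{proof}

\end{document}
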